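\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fU}{\mathfrak U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
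\newcommand{\cV}{\mathcal V}
\newcommand{\bB}{\mathbf B}
\newcommand{\bN}{\mathbf N}
\newcommand{\bT}{\mathbf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\bla}{{\underline\lambda}}
\newcommand{\bmu}{{\underline\mu}}
\newcommand{\bnu}{{\underline\nu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Rep}{2\mathrm{Rep}}
\newcommand{\Adj}{\mathsf{Adj}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Coherent 2-representations and Schur--Weyl duality]{Coherent 2-representations, Schur--Weyl duality and the Kac--Moody 2-category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rouquier defined the Kac--Moody $2$-category by freely adjoining adjoints and then inverting certain mates. We carry out this construction in $(\infty,2)$-categories and study its representations on stable $\infty$-categories. For every semisimple Lie algebra, we prove that the simple $2$-representations have duals, and we compute all morphism categories between their tensor products. For $\fsl_2$ the answer is given by Khovanov's arc algebras. As applications, we reconstruct the derived category of any finite $2$-representation of $\fsl_N$ from its multiplicity categories, and we identify Webster's coloured homology of the unknot with the Koszul dual of an $E_2$-algebra of bubbles. We deduce that the classical Kac--Moody $2$-category, unlike the walking adjunction, does not keep its universal property among $(\infty,2)$-categories.
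\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Several basic $2$-categories are characterized by the adjunctions which they classify, and one would like to know whether they keep this role in higher category theory. Riehl and Verity proved that the walking adjunction does \cite{RV}. Abell\'an recently developed a general theory of freely adjoining adjoints and used it to prove the same for the simplex $2$-category \cite{Abe}. In representation theory, the main example is the Kac--Moody $2$-category $\cU$ of a Lie algebra $\g$ \cite{Rou08,KL3,Bru}. It is obtained from the Khovanov--Lauda--Rouquier (KLR) $2$-category by adjoining right adjoints and inverting a list of mates.

One reason for introducing $\cU$ was the programme of Crane and Frenkel \cite{CF}. Link homologies should come from a $2$-category of $2$-representations, just as the Jones polynomial comes from the representations of quantum $\fsl_2$. For this one has to know the morphisms. For ordinary representations, the intertwiners between tensor products are the invariant tensors, and for $\fsl_2$ they form the Temperley--Lieb category. For $2$-representations, many intertwining functors have been constructed \cite{BFK,Web17,MW}, but we know of no description of all of them. The expected answer is not even visible on the underlying functors. The vector $2$-representation of $\fsl_2$ over a field $k$ is a product of two copies of $D(k)$, so its identity functor has no endomorphisms of positive degree. In Khovanov's theory, however, a single strand has the endomorphism algebra $k[t]/t^2$.

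We show that the higher coherences supply exactly what is missing. Let $\g$ be semisimple, and let $\fU^\infty$ be the result of Rouquier's construction performed in $k$-linear $(\infty,2)$-categories. We call its modules in presentable stable $\infty$-categories \emph{$2$-representations}, and write $\Fun_\g(V,W)$ for their morphism categories. Each of them is a module over the derived monoidal category $\bB$ of the KLR algebras. For a sequence $\bla=(\la_1,\dots,\la_n)$ of dominant weights, the derived category $L(\bla)$ of Webster's algebra $T^\bla$ is a $2$-representation which categorifies the corresponding tensor product. We set $\la^*=-w_0\la$ and $\bla^*=(\la_n^*,\dots,\la_1^*)$. Our first result says that simple $2$-representations have duals.

\begin{thmint}[Theorems \ref{thm:tensor} and \ref{thm:duality}]
For each dominant weight $\la$ there is an endofunctor $-\otimes L(\la)$ of the $(\infty,2)$-category of graded $\bB$-modules, with $L(\bmu)\otimes L(\la)\simeq L(\bmu,\la)$, and there are natural equivalences
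\[
\Fun_\bB(V\otimes L(\la),W)\simeq\Fun_\bB(V,W\otimes L(\la^*)).
\]
\end{thmint}

Write $\Inv(W)$ for the full subcategory of $W$ on the objects of weight zero which are annihilated by all Chevalley functors. Belonging to $\Inv(W)$ is a property of a single object, whereas a morphism of $2$-representations carries an infinite tower of coherence data. The main theorem identifies the two notions.

\begin{thmint}[Theorem \ref{thm:main}]\label{int:main}
For all sequences $\bla$ and $\bmu$ of dominant weights, there is an equivalence of stable $\infty$-categories
\[
\Fun_\g(L(\bla),L(\bmu))\simeq\Inv L(\bmu,\bla^*).
\]
\end{thmint}

\subsection*{Applications}
Our first application is a categorified Schur--Weyl duality. Let $L^{\otimes n}=L(1,\dots,1)$ be the $n$-th tensor power of the vector $2$-representation of $\fsl_2$, and write $\Fun^c_\g$ for the morphisms which preserve compact objects. Let $H^r$ be Khovanov's arc algebra \cite{Kho}, viewed as a non-negatively graded dg algebra with zero differential.

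\begin{thmint}[Theorem \ref{thm:arc}]
Let $k=\mathbb C$ and $m+n=2r$. Then
\[
\Fun^c_{\fsl_2}(L^{\otimes m},L^{\otimes n})\simeq\Perf(H^r).
\]
\end{thmint}

The algebras underlying Khovanov's tangle invariant are thus determined by the $2$-representation theory of $\fsl_2$. The other half of Schur--Weyl duality recovers a representation from its multiplicity spaces. For $\g=\fsl_N$, let $\fF$ be the full sub-$(\infty,2)$-category on those $L(\bla)$ for which every $\la_a$ is fundamental. Its morphism categories are given by Theorem \ref{int:main}.

\begin{thmint}[Theorem \ref{thm:reconstruction}]\label{int:rec}
The functor $V\mapsto\Fun_{\fsl_N}(-,V)$ to presheaves on $\fF$ is fully faithful on the $2$-representations $\Ind D^b(\cV)$, where $\cV$ is a finite abelian $2$-representation in the sense of Definition \ref{def:finite}.
\end{thmint}

Finally, we return to the universal property of $\cU$. In the additive theory, the $2$-representations of highest weight $\la$ are governed by a polynomial ring of bubbles \cite{CR,Rou08,Rou12}. In the coherent theory this ring is replaced by an $E_2$-algebra.

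\begin{thmint}[Theorems \ref{thm:bubbles} and \ref{thm:failure}]\label{int:bubbles}
The $2$-representations of highest weight $\la$ are equivalent to the categories linear over an augmented $E_2$-algebra $Z_\la$. Up to shift and linear duality, the Koszul dual of $Z_\la$ computes Webster's $\la$-coloured homology of the unknot.

If $\g$ has a minuscule fundamental weight, then the canonical functor from $\fU^\infty$ to perfect complexes over $\cU$ is not an equivalence. For $\fsl_2$, there is a $2$-representation which does not extend to $\cU$.
\end{thmint}

The proof shows that, over the classical $2$-category, the identity of the vector $2$-representation has an infinite-dimensional endomorphism algebra. It is therefore $\fU^\infty$, rather than $\cU$, whose representations produce Khovanov's algebra $k[t]/t^2$.

\subsection*{Relation to the literature}
We rely throughout on Webster's algebras \cite{Web17}. The module $C_\la$ which defines our coevaluation is his, and he proved the straightening isomorphisms for the underlying cup and cap functors between the categories $L(\bla)$. Mackaay and Webster constructed a skew Howe dual action on these categories in type $A$ \cite{MW}, following earlier work on category $\mathcal O$ \cite{BFK,Str}. These results produce intertwiners. In order to classify them, we prove the duality coherently, for bimodule categories over $\bB$, and we compute the relative tensor products of these bimodules.

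Three of our tools adapt known ones. Lemma \ref{lem:mackey} is a Mackey sequence as in \cite{KL1}. Lemma \ref{lem:vanishing} rests on the comparison of induction and coinduction in \cite{LV}. Lemma \ref{lem:R} is a form of the exact sequence of Kang and Kashiwara \cite{KK}, which we use in the manner of the braiders of \cite{KKOP}.

A tensor product of dg $2$-representations was announced in \cite{Rou08}; see also \cite{McM}. We only tensor with the $L(\la)$, and we make no comparison with those constructions. We also leave open Theorem \ref{int:rec} outside type $A$, and the non-equivalence in Theorem \ref{int:bubbles} for $E_8$, $F_4$ and $G_2$.

\section{Preliminaries}

This section fixes notation and states the results on diagrammatic algebras that we use. We ignore the internal grading of these algebras.

\subsection{Generalities on module categories}

\begin{notation}
We fix a field $k$.
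\begin{itemize}
\item $\cP$ is the symmetric monoidal $(\infty,2)$-category of $k$-linear presentable stable $\infty$-categories and colimit-preserving linear functors. Mapping complexes are denoted by $\RHom$. A class of objects \emph{generates} if it does so under colimits and shifts.
\item A \emph{linear} $(\infty,2)$-category is one enriched in idempotent-complete $k$-linear stable $\infty$-categories.
\item A \emph{module} over a small $k$-linear category $\cC$ is a contravariant linear functor to vector spaces. We write $D(\cC)\in\cP$ for the derived category, and we identify objects of $\cC$ with representable modules. The assignment $\cC\mapsto D(\cC)$ is symmetric monoidal.
\item $\g$ is a semisimple Lie algebra with weight lattice $\Lambda$, simple roots $\alpha_i$ and simple coroots $h_i$, for $i\in I$. We write $\mu^i=\langle h_i,\mu\rangle$. The word \emph{graded} refers to $\Lambda$, and functors between graded categories preserve weights.
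\end{itemize}
\end{notation}

\begin{remark}\label{rem:mates}
Let $\Phi$ be a morphism of modules or bimodules over algebras in $\cP$, and suppose that its underlying functor has a left or a right adjoint in $\cP$. The adjunction lifts to modules precisely when the mates of the structure maps of $\Phi$ are invertible \cite[\S7.3.2]{HA}. It suffices to check this on objects whose products generate the acting algebra. A lifted adjunction is preserved by relative tensor products.
\end{remark}

\subsection{The KLR and Webster categories}

Choose the usual homogeneous KLR polynomials $Q_{ij}(s,t)=Q_{ji}(t,s)$ for $\g$, with $Q_{ii}=0$. We call the elements of $I$ \emph{black} letters and the dominant weights \emph{red} letters, and we put $Q_{i\la}(s,t)=Q_{\la i}(t,s)=s^{\la^i}$.

\begin{definition}
Let $\cT$ be the strict monoidal $k$-linear category whose objects are the words in these letters. It is generated by dots $x\colon i\to i$ on black letters and by crossings $\tau\colon ab\to ba$ of letters which are not both red. We set $x=0$ on red letters. On the words $ab$ and $abc$ with at most one red letter, we impose
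\begin{gather*}
\tau x_2-x_1\tau=x_2\tau-\tau x_1=\delta_{ab},\qquad \tau^2=Q_{ab}(x_1,x_2),\\
\tau_2\tau_1\tau_2-\tau_1\tau_2\tau_1=\delta_{ac}\,\frac{Q_{ab}(x_3,x_2)-Q_{ab}(x_1,x_2)}{x_3-x_1}.
\end{gather*}
The letter $\la$ has weight $\la$, and the letter $i$ has weight $-\alpha_i$. Let $\cT^\bla$ be the full subcategory of words whose red letters form the sequence $\bla$. Then $\cB=\cT^\emptyset$ is the KLR category. We put $\bT=D(\cT)$, $\bT^\bla=D(\cT^\bla)$ and $\bB=D(\cB)$, and we write $\circ$ for the Day convolution.
\end{definition}

The category $\cT^\bla$ is Webster's $\tilde T^\bla$. Unless stated otherwise, a module is a $\cT$-module. The right adjoints of $u\circ-$ and $-\circ v$ are given by
\[
(l_uY)(w)=Y(uw),\qquad (r_vY)(w)=Y(wv).
\]
We call $Y$ \emph{left cyclotomic} if $l_iY=0$ for all $i\in I$, and \emph{right cyclotomic} if $r_iY=0$ for all $i\in I$.

We use two symmetries. Reversing all words and changing the sign of each crossing $ii\to ii$ gives the \emph{mirror} involution, which reverses $\circ$. Turning diagrams upside down gives a duality $Y\mapsto Y^\vee$ on finite-dimensional modules, with $\RHom(X,Y)\simeq\RHom(Y^\vee,X^\vee)$.

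\begin{definition}
Let $T^\bla$ be the quotient of $\cT^\bla$ by the morphisms which factor through words beginning with a black letter. Its modules are the left cyclotomic $\cT^\bla$-modules, and we write $P_u$ for the one represented by the word $u$. The right action of $\cB$ on $T^\bla$ makes $L(\bla)=D(T^\bla)$ a graded right $\bB$-module. We put $\one=L(\emptyset)=D(k)$.
\end{definition}

For a single weight, $T^\la$ is the cyclotomic KLR category. It is the quotient of $\cB$ by the relations $x_1^{\la^i}=0$ on words beginning with $i$.

\subsection{The Kac--Moody 2-category}

Consider a graded right action of $\cB$ in which the functors $F_i=-\circ i$ have right adjoints $E_i$, with units $\eta$ and counits $\epsilon$. Let $\sigma_{ij}\colon F_jE_i\to E_iF_j$ be the mate of the crossing. \emph{Rouquier's conditions} require that $\sigma_{ij}$ be invertible for $i\ne j$, and that in each weight $\mu$, with $n=\mu^i$, the following map be invertible:
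\begin{equation}\label{eq:rho}
\begin{aligned}
\bigl(\sigma_{ii},(E_ix^a\cdot\eta)_{0\le a<n}\bigr)&\colon F_iE_i\oplus\id^{\oplus n}\to E_iF_i &&(n\ge0),\\
\bigl(\sigma_{ii},(\epsilon\cdot x^aE_i)_{0\le a<-n}\bigr)&\colon F_iE_i\to E_iF_i\oplus\id^{\oplus-n} &&(n\le0).
\end{aligned}
\end{equation}
The Kac--Moody $2$-category $\cU$ is the universal ordinary additive $k$-linear $2$-category with objects $\Lambda$ and these data. Our $E$ and $F$ are interchanged with respect to \cite{Rou08,Bru}. We need two consequences of the presentation.
\begin{itemize}
\item[(U1)] $E_i$ is also left adjoint to $F_i$ \cite{Bru}.
\item[(U2)] Let $m\ge0$. The identity of $\mu$ is a retract of $E_i^mF_i^m$ if $\mu^i=m$, and of $F_i^mE_i^m$ if $\mu^i=-m$ \cite[\S4.1]{Rou08}, \cite[\S5]{KLMS}.
\end{itemize}

\begin{theorem}[{\cite[\S\S3--5 and \S7]{Web17}}]\label{thm:webster}
The following statements hold.
\begin{itemize}
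\item[(W1)] Choose a reduced diagram for each label-preserving bijection from $u$ to $v$ which preserves the order of the red letters. These diagrams form a basis of $\cT(u,v)$ over the polynomial ring in the dots at either end. A diagram with $c$ crossings is a combination of basis elements with at most $c$ crossings.
\item[(W2)] $T^\bla$ is finite-dimensional, with nilpotent dots. On its modules, the functors $F_i$ and $E_i=r_i$ are exact and satisfy Rouquier's conditions. They categorify the tensor product of the irreducible representations with highest weights $\la_1,\dots,\la_n$.
\item[(W3)] The part of $T^\la$ of weight $-\la^*$ is a matrix algebra over $k$. We denote its simple module by $K_\la$.
\item[(W4)] If all $\la_a$ are minuscule, then $T^\bla$ is quasi-hereditary, and hence has finite global dimension.
\end{itemize}
\end{theorem}

\section{Coherent 2-representations}

\begin{definition}
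Let $\fB$ be the linear $(\infty,2)$-category with objects $\Lambda$ in which $\fB(\mu,\nu)$ consists of the compact objects of $\bB$ of weight $\nu-\mu$. Adjoin a right adjoint $E_i$ to each $F_i\colon\mu\to\mu-\alpha_i$, by a pushout along the linearization of the functor $[1]\to\Adj$ to the walking adjunction. Then invert the $2$-morphisms in Rouquier's conditions, by a second pushout. We denote the result by $\fU^\infty$. A \emph{$2$-representation} is a linear functor $\fU^\infty\to\cP$, and these form an $(\infty,2)$-category $\Rep(\g)$.
\end{definition}

Let $\fU$ be obtained from $\cU$ by taking perfect complexes in each morphism category. There is a canonical functor $\fU^\infty\to\fU$. In the other direction, $\cU$ maps to the homotopy $2$-category of $\fU^\infty$, so (U1) and (U2) hold in $\fU^\infty$.

\begin{remark}\label{rem:universal}
Linear functors $\fB\to\cP$ are the same as graded right $\bB$-modules. By \cite[Theorem 5.1]{Abe}, functors out of $\Adj$ form a locally full sub-$(\infty,2)$-category of the functors out of $[1]$, given by the left adjoints and the adjointable squares. Hence $\Rep(\g)$ is a locally full sub-$(\infty,2)$-category of graded $\bB$-modules. Its objects are the modules in which the $F_i$ have right adjoints in $\cP$ and Rouquier's conditions hold. Its morphisms are the $\bB$-linear functors $\Phi$ whose mates $\Phi E_i\to E_i\Phi$ are invertible. In particular, $L(\bla)$ is a $2$-representation by (W2).

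Each morphism category of $\fU^\infty$ is the thick closure of the words in the $E_i$ and $F_i$. Indeed, these closures form a locally full sub-$(\infty,2)$-category, and the universal property provides a section of its inclusion.
\end{remark}

For the modules of interest, the condition on morphisms is automatic.

\begin{theorem}\label{thm:automatic}
Let $V$ and $W$ be $2$-representations, and suppose that $V$ has finitely many nonzero weight categories. Then $\Fun_\g(V,W)\to\Fun_\bB(V,W)$ is an equivalence.
\end{theorem}

\begin{proof}
Let $\Phi$ be $\bB$-linear. Fix $i$ and omit it from the notation. Let $\beta\colon\Phi E\to E\Phi$ be the mate, and write $V_n$ for the sum of the $V_\mu$ with $\mu^i=n$. The equivalence $F\Phi\simeq\Phi F$ respects dots and crossings. Since mates are compatible with pasting, $\beta$ respects $\sigma$ and the dotted units and counits. The equivalences \eqref{eq:rho} therefore identify $\beta_{Fv}$ with $F(\beta_v)$, up to adding identity maps as direct summands. Thus
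\begin{equation}\label{eq:beta}
\beta_{Fv}\text{ is invertible}\iff F(\beta_v)\text{ is invertible}.
\end{equation}
More precisely, the cofibre of $\beta_{Fv}$ is equivalent to $F$ applied to the cofibre of $\beta_v$.

We show that $\beta$ is invertible on $V_n$ by descending induction. Suppose that this is known on $V_m$ for all $m>n$. By \eqref{eq:beta}, it then holds on all retracts of objects $F^ay$ with $y\in V_{n+2}$. Let $v\in V_n$. If $n<0$, then $v$ is a retract of $FEv$, and we are done.

If $n\ge0$, then $v'=F^{n+1}v$ lies in $V_{-n-2}$. By (U2) it is a retract of $F^{n+2}E^{n+2}v'$, so $\beta_{v'}$ is invertible. Hence $F^{n+1}$ annihilates the cofibre $c\in W_{n+2}$ of $\beta_v$. By (U2) again, $c$ is a retract of $E^{n+2}F^{n+2}c=0$.
\end{proof}

\begin{lemma}\label{lem:rightadjoint}
If the underlying functor of a morphism $\Phi$ of $2$-representations has a right adjoint $\Phi^R$ in $\cP$, then $\Phi$ has a right adjoint in $\Rep(\g)$.
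\end{lemma}

\begin{proof}
Let $A$ be one of the $E_i$ or $F_i$. It has a left adjoint $A^L$ in $\fU^\infty$ by (U1). The mate $A\Phi^R\to\Phi^RA$ is conjugate to the mate $A^L\Phi\to\Phi A^L$. The latter is inverse to the naturality constraint of $\Phi$ at $A^L$. Now apply Remark \ref{rem:mates}.
\end{proof}

\section{Duals of simple 2-representations}

\begin{definition}
For a graded right $\bB$-module $V$, we put $V\otimes L(\la)=V\otimes_\bB\bT^\la$.
\end{definition}

We first show that this operation produces Webster's categories. We then prove that the bimodules $\bT^\la$ and $\bT^{\la^*}$ are dual.

\subsection{Shuffles}

By (W1), the convolution product is exact in each variable and is given by the \emph{shuffle formula}
\begin{equation}\label{eq:shuffle}
(X\circ Y)(w)=\bigoplus X(w')\otimes Y(w'').
\end{equation}
The sum runs over the splittings of $w$ into two subwords such that all red letters of $w'$ precede those of $w''$. We write $w\setminus p$ for the word obtained by deleting position $p$ from $w$.

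\begin{lemma}\label{lem:mackey}
For a module $Y$ and $j\in I$, there is an exact sequence
\[
0\to(j\circ r_vY)(u)\to(j\circ Y)(uv)\to(j\circ l_uY)(v)\to0,
\]
natural in the words $u$ and $v$, whose first map is the canonical one.
\end{lemma}

\begin{proof}
Let $z$ be the dot on $j$. The middle term is $\bigoplus_pk[z]\otimes Y(uv\setminus p)$, where $p$ runs over the positions of the letter $j$. The first map is the inclusion of the summands with $p$ in $u$.

Precomposition with the diagram $uj\to ju$ in which $j$ crosses $u$ maps $k[z]\otimes Y(uv')$ to the cokernel at $(u,jv')$. Sliding a dot or a crossing through this diagram produces error terms with fewer than $|u|$ crossings. By (W1), these lie in the summands with $p$ in $u$. Our map is therefore natural in $u$, in $v'$ and in the dot. It induces a natural map from $(j\circ l_uY)(v)$ to the cokernel, which is bijective by \eqref{eq:shuffle}.
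\end{proof}

\begin{lemma}\label{lem:vanishing}
If $G$ is a right cyclotomic module, then $\RHom(G,j\circ Y)=0$ for every module $Y$ and every $j\in I$.
\end{lemma}

\begin{proof}
Regard $r_j$ as an exact functor from modules to modules with an endomorphism $z$. By (W1), we have $r_j(w)=\bigoplus_q(w\setminus q)[z]$, where $q$ runs over the positions of $j$ in $w$. The generators are the diagrams $(w\setminus q)j\to w$ which move the last strand to position $q$. Thus $r_j$ preserves projectives, and its right adjoint $J$ satisfies $(JM)(w)=\bigoplus_qM(w\setminus q)$.

Lemma \ref{lem:mackey} with $v=j$ gives a map $r_j(j\circ Y)\to Y[z]$, and hence a map $j\circ Y\to J(Y[z])$. Evaluate it at a word $w$ of length $n$. Its component from the summand $p$ to the summand $q$ is computed from the composite
\[
(w\setminus q)j\to w\to j(w\setminus p)
\]
by keeping the basis elements which connect the last strand to the first. These have at least $n-1$ crossings, and the composite has $(n-q)+(p-1)$. So the component vanishes for $p<q$, and it is the identity for $p=q$. Hence $j\circ Y\cong J(Y[z])$, and
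\[
\RHom(G,j\circ Y)\simeq\RHom(r_jG,Y[z])=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:R}
Let $Y$ be a finite-dimensional $T^\bla$-module. There are maps $R_u\colon u\circ Y\to Y\circ u$, natural in $u\in\cB$, with $R_\emptyset=\id$ and $R_{uv}=(R_u\circ v)(u\circ R_v)$. For $i\in I$ they fit into an exact sequence
\[
0\to i\circ Y\xrightarrow{R_i}Y\circ i\to F_iY\to0.
\]
\end{lemma}

\begin{proof}
Let $u$ and $u'$ be black words of the same length. Since $Y$ is left cyclotomic, the only splitting which contributes to $(Y\circ u')(uw)$ is the one whose second subword is the initial segment $u$. By (W1), a diagram $uw\to w'u'$ with fewer than $|u||w|$ crossings therefore annihilates $y\otimes\id_{u'}$ for every $y\in Y(w')$.

Let $\tau_{u,w}\colon uw\to wu$ be the diagram in which $u$ crosses $w$. Send $y\in Y(w)$ to $(y\otimes\id_u)\tau_{u,w}$. The error terms from sliding a dot or a crossing through $\tau_{u,w}$ have fewer than $|u||w|$ crossings, so they act by zero. We thus get a map $Y\to l_u(Y\circ u)$, and its adjoint $R_u$ is natural in $u$. Multiplicativity follows from $\tau_{uv,w}=(\tau_{u,w}v)(u\tau_{v,w})$.

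For $j\in I$, the map $l_jR_i$ is the identity of $Y[z]$ if $j=i$, and has zero source and target otherwise. So the cokernel of $R_i$ is left cyclotomic. Every map from $i\circ Y$ to a left cyclotomic module is zero. The cokernel is therefore the largest left cyclotomic quotient of $Y\circ i$, which is $F_iY$. It is finite-dimensional by (W2).

Finally, $R_i$ commutes with the dot $z$ on $i$. By \eqref{eq:shuffle}, its source and target are free $k[z]$-modules of the same finite rank. Since its cokernel is torsion, it is injective.
\end{proof}

\subsection{Tensor products}

Let $\bB_+\subset\bB$ be the sum of the components of nonzero weight. Then $\one$ is the cofibre of $\bB_+\to\bB$ in graded right $\bB$-modules.

\begin{proposition}\label{prop:cyclotomic}
The canonical functor $\one\otimes_\bB\bT^\bla\to L(\bla)$ is an equivalence. The restriction functor $L(\bla)\to\bT^\bla$ is fully faithful, and each $P_u$ is compact in $\bT$.
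\end{proposition}

\begin{proof}
Let $\bN\subset\bT$ be generated by the words which begin with a black letter. It is a right ideal, and its right orthogonal consists of the left cyclotomic complexes. The category $\one\otimes_\bB\bT$ is the Verdier quotient $\bT/\bN$.

We claim that $P_u$ is compact and that the kernel of $u\to P_u$ lies in $\bN$. We argue by induction on $u$. If $\mu$ is red, then $P_u\circ\mu$ is left cyclotomic by \eqref{eq:shuffle}, so it equals $P_{u\mu}$. If $i$ is black, then Lemma \ref{lem:R} gives an exact sequence $0\to i\circ P_u\to P_u\circ i\to P_{ui}\to0$, whose first term lies in $\bN$. This proves the claim.

It follows that the mapping complex from $u$ to $v$ in $\bT/\bN$ is $P_v(u)=T^\bla(u,v)$. The words are compact generators of the quotient, so the first assertion holds. Restriction is then right adjoint to a Verdier quotient, and so it is fully faithful.
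\end{proof}

\begin{theorem}\label{thm:tensor}
Convolution induces an equivalence of bimodules
\[
\Psi\colon\bT^\bla\otimes_\bB\bT^\mu\xrightarrow{\ \simeq\ }\bT^{\bla,\mu}.
\]
In particular, $L(\bla)\otimes L(\mu)\simeq L(\bla,\mu)$.
\end{theorem}

\begin{proof}
We may forget the grading. Let $G$ be the mirror image of the finite-dimensional module $\bigoplus_wP_{\mu w}$, where $w$ runs over the black words. It is right cyclotomic, and it is compact by Proposition \ref{prop:cyclotomic}. So the right adjoint $r_G$ of $-\circ G$ preserves colimits. We make two claims.
\begin{enumerate}
\item The objects $X\circ G$ with $X\in\bT^\bla$ generate $\bT^{\bla,\mu}$.
\item The canonical map $\theta\colon X\circ r_GY\to r_G(X\circ Y)$ is invertible for all $X\in\bT$, all sequences $\bnu$ and all $Y\in\bT^{\bnu,\mu}$.
\end{enumerate}

For (1), note that $\mu$ is a summand of $G$, so the subcategory in question contains the words which end in $\mu$. By the mirror image of Lemma \ref{lem:R}, the cofibre of $G\circ i\to i\circ G$ is a summand of $G$. The subcategory is therefore stable under $-\circ i$, and it contains all words.

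For (2), we may assume that $X$ is a single letter and that $Y$ is a module. The value of $\theta$ at a word $u$ is obtained by applying $\RHom(G,-)$ to the map of $\cT^\mu$-modules
\[
\bigl(v\mapsto(X\circ r_vY)(u)\bigr)\longrightarrow\bigl(v\mapsto(X\circ Y)(uv)\bigr).
\]
Indeed, both descriptions are exact in the compact object $G$, and they agree naturally on words. If $X$ is red, this map is an isomorphism by \eqref{eq:shuffle}, because $X\circ Y$ has at least two red strands and $v$ contains only the last one. If $X=j$ is black, then Lemma \ref{lem:mackey} shows that it is injective with cokernel the $\cT^\mu$-component of $j\circ l_uY$. Lemma \ref{lem:vanishing} now proves (2).

By (2) and Remark \ref{rem:mates}, the adjunction between $-\circ G\colon\bB\to\bT^\mu$ and $r_G$ is left $\bB$-linear. Tensoring with $\bT^\bla$ gives an adjunction between $X\mapsto X\boxtimes G$ and $\id\boxtimes r_G$. The image of the left adjoint generates $\bT^\bla\otimes_\bB\bT^\mu$, by the case $\bla=\emptyset$ of (1). The mate $\id\boxtimes r_G\to r_G\Psi$ is given by $\theta$ on the generators $X\boxtimes Y$, so it is invertible. Hence, for every object $M$,
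\[
\RHom(X\boxtimes G,M)\simeq\RHom(X,r_G\Psi M)\simeq\RHom(X\circ G,\Psi M).
\]
Thus $\Psi$ is fully faithful, and it is essentially surjective by (1). The last assertion follows from Proposition \ref{prop:cyclotomic}.
\end{proof}

\subsection{Coherent cups and caps}

On objects of weight zero we have $F_iE_i\simeq E_iF_i$. By the triangle identities, such an object is annihilated by $E_i$ if and only if it is annihilated by $F_i$. The next module appears in \cite[\S7]{Web17}.

\begin{lemma}\label{lem:C}
There is a unique simple $\cT^{\la,\la^*}$-module $C_\la$ of weight zero which is both left and right cyclotomic. It satisfies $r_{\la^*}C_\la=K_\la$ and $C_\la^\vee\cong C_\la$, and its mirror image is $C_{\la^*}$.
\end{lemma}

\begin{proof}
A module which is left and right cyclotomic is supported on the words $\la w\la^*$. By the defining relations, it is the same as a $T^\la$-module $K$ such that the dot on $E_iK$ satisfies $x^n=0$ for $n=(\la^*)^i$ and every $i$. By (W3), it remains to check this for $K=K_\la$.

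We have $F_iK=0$, because $-\la^*$ is the lowest weight. So $F_iE_iK\cong K^{\oplus n}$ by \eqref{eq:rho}, and $\End(E_iK)\cong\Hom(F_iE_iK,K)$ has dimension $n$. The dot is a nilpotent element of this algebra, and therefore $x^n=0$. The last two assertions follow from uniqueness.
\end{proof}

\begin{construction}\label{cons:cup}
Since $E_iC_\la=0$, we have $F_iC_\la=0$. By Lemma \ref{lem:R}, the maps $R_u\colon u\circ C_\la\to C_\la\circ u$ are isomorphisms. They make $u\mapsto u\circ C_\la$ a functor of ordinary $\cB$-bimodule categories.

To derive it, choose a small full monoidal subcategory $\cH$ of homogeneous modules which contains $C_\la$ and all words. We obtain a functor of $\bB$-bimodules $\bB\to D(\cH)$. The restriction $D(\cH)\to\bT$ is right adjoint to a fully faithful monoidal functor, so it is a lax monoidal retraction. It is monoidal, because $\circ$ is exact. The composite is a functor of graded $\bB$-bimodules
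\[
c_\la\colon\bB\to\bT^{\la,\la^*}.
\]
It is $-\circ C_\la$ as a functor of left modules, and $C_\la\circ-$ as a functor of right modules.
\end{construction}

\begin{lemma}\label{lem:cap}
The functor $c_\la$ has a left adjoint $c_\la^L$ in graded $\bB$-bimodules.
\end{lemma}

\begin{proof}
By \eqref{eq:shuffle}, the functor $c_\la$ preserves limits, so its underlying functor has a left adjoint. By Remark \ref{rem:mates}, we have to check that the left adjoint commutes with $j\circ-$ and $-\circ j$ for $j\in I$. After passing to right adjoints, the two mates become the canonical maps
\[
(l_jb)\circ C_\la\to l_j(b\circ C_\la),\qquad C_\la\circ r_jb\to r_j(C_\la\circ b).
\]
These are invertible by \eqref{eq:shuffle}, because $l_jC_\la=r_jC_\la=0$.
\end{proof}

The zig-zag identities reduce to one computation and a rigidity property of $\bT^\la$.

\begin{lemma}\label{lem:line}
The complex $\RHom(C_\la\circ\la,\la\circ C_{\la^*})$ has one-dimensional total cohomology.
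\end{lemma}

\begin{proof}
By adjunction and \eqref{eq:shuffle}, this complex is $\RHom(C_\la,\la\circ K_{\la^*})$. The module $\la\circ K_{\la^*}$ is supported on the words $\la\la^*w$, where it is given by $K_{\la^*}$, so it is self-dual. It therefore suffices to compute $h(\la,K_{\la^*})$, where
\[
h(X,Y)=\RHom(X\circ Y,C_\la)
\]
for finite-dimensional modules $X$ over $T^\la$ and $Y$ over $T^{\la^*}$. Lemma \ref{lem:R} gives exact sequences
\begin{gather*}
0\to X\circ i\circ Y\to X\circ Y\circ i\to X\circ F_iY\to0,\\
0\to i\circ X\circ Y\to X\circ i\circ Y\to F_iX\circ Y\to0.
\end{gather*}
The functor $\RHom(-,C_\la)$ vanishes on $X\circ Y\circ i$ and on $i\circ X\circ Y$. Hence
\[
h(X,F_iY)\simeq h(F_iX,Y)[-1].
\]

Choose a black word $w$ with $d=\dim K_{\la^*}(\la^*w)>0$. Let $\bar w$ be its reverse and $\ell$ its length. By (W3), we have $P_{\la^*w}\cong K_{\la^*}^{\oplus d}$. Moving the letters across one at a time gives
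\[
h(\la,K_{\la^*})^{\oplus d}\simeq h(P_{\la\bar w},\la^*)[-\ell]\simeq\RHom(P_{\la\bar w},K_\la)[-\ell]\simeq K_\la(\la\bar w)[-\ell],
\]
where the last step uses Proposition \ref{prop:cyclotomic}. Since $C_\la$ and $C_{\la^*}$ are mirror images, $K_\la(\la\bar w)=C_\la(\la\bar w\la^*)$ has dimension $d$. Thus $h(\la,K_{\la^*})\simeq k[-\ell]$.
\end{proof}

\begin{lemma}\label{lem:endofunctor}
A bimodule endofunctor $S$ of $\bT^\la$ which sends the word $\la$ to a shift of itself is an equivalence.
\end{lemma}

\begin{proof}
After a shift, we may assume that $S(\la)\simeq\la$. The bimodule structure gives equivalences $S(u\la v)\simeq u\la v$. Through these, $S$ restricts to an endofunctor of $\cT^\la$ which fixes the objects and commutes with both actions of $\cB$. It therefore fixes the dots and the black crossings.

By (W1), it multiplies the crossings $i\la\to\la i$ and $\la i\to i\la$ by polynomials $f_i(x)$ and $g_i(x)$. The composite of these crossings is $x^{\la^i}$, so $f_ig_i=1$. Hence $S$ rescales each generator by a nonzero scalar. It is an automorphism of $\cT^\la$, and so an equivalence on $\bT^\la$.
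\end{proof}

\begin{theorem}\label{thm:duality}
For all graded right $\bB$-modules $V$ and $W$, the functor
\[
\Theta\colon\Fun_\bB(V\otimes L(\la),W)\to\Fun_\bB(V,W\otimes L(\la^*)),\qquad f\mapsto(f\boxtimes\id)(\id\boxtimes c_\la),
\]
is an equivalence.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:tensor} and Lemma \ref{lem:cap}, we have bimodule functors
\[
c_\la\colon\bB\to\bT^\la\otimes_\bB\bT^{\la^*},\qquad c_{\la^*}^L\colon\bT^{\la^*}\otimes_\bB\bT^\la\to\bB.
\]
Consider the zig-zags $S=(\id\boxtimes c^L_{\la^*})(c_\la\boxtimes\id)$ on $\bT^\la$ and $S'=(c^L_{\la^*}\boxtimes\id)(\id\boxtimes c_\la)$ on $\bT^{\la^*}$. The adjunction of Lemma \ref{lem:cap} is preserved by relative tensor products. Therefore
\begin{align*}
\RHom(S(\la),\la)&\simeq\RHom(C_\la\circ\la,\ \la\circ C_{\la^*}),\\
\RHom(S'(\la^*),\la^*)&\simeq\RHom(\la^*\circ C_\la,\ C_{\la^*}\circ\la^*).
\end{align*}
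The first complex is one-dimensional by Lemma \ref{lem:line}. So is the second, by the mirror image of that lemma for $\la^*$. The component of $\bT^\la$ of weight $\la$ is a copy of $D(k)$, generated by the word $\la$, and likewise for $\la^*$. By Lemma \ref{lem:endofunctor}, both $S$ and $S'$ are equivalences.

Put $\Theta'(g)=(\id\boxtimes c^L_{\la^*})(g\boxtimes\id)$. Then $\Theta'\Theta$ is precomposition with $\id\boxtimes S$, and $\Theta\Theta'$ is postcomposition with $\id\boxtimes S'$. Both are equivalences, and hence so are $\Theta$ and $\Theta'$.
\end{proof}

\subsection{A formula for the morphism categories}

\begin{theorem}\label{thm:main}
For all sequences $\bla$ and $\bmu$, there is an equivalence
\[
\Fun_\g(L(\bla),L(\bmu))\simeq\Inv L(\bmu,\bla^*).
\]
It sends the identity of $L(\la)$ to $C_\la$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:automatic}, we may replace $\Fun_\g$ by $\Fun_\bB$. Applying Theorems \ref{thm:tensor} and \ref{thm:duality} once for each entry of $\bla$, we obtain $\Fun_\bB(\one,W)$ with $W=L(\bmu,\bla^*)$.

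Since $\one$ is the cofibre of $\bB_+\to\bB$, this category is the fibre of
\[
W_0\simeq\Fun_\bB(\bB,W)\to\Fun_\bB(\bB_+,W)
\]
over the zero functor. That fibre is the full subcategory of $W_0$ on the objects annihilated by all $F_i$, which is $\Inv(W)$. The last assertion follows from the formula for $\Theta$.
\end{proof}

\section{Applications}

\subsection{Khovanov's arc algebras}

\begin{proposition}\label{prop:minuscule}
Suppose that all entries of $\bla$ and $\bmu$ are minuscule. Let $S$ be the sum of the simple $T^{\bmu,\bla^*}$-modules of weight zero which are annihilated by all $E_i$. Then
\[
\Fun_\g^c(L(\bla),L(\bmu))\simeq\Perf(\REnd(S)).
\]
\end{proposition}

\begin{proof}
Consider functors between the categories $L(\bnu)$ with minuscule entries. If $f$ preserves compact objects, then so does $f\boxtimes\id$, since the objects $P_u\boxtimes v=P_{uv}$ are compact generators. The functor $\id\boxtimes c_\la$ sends $P_u$ to the finite-dimensional module $P_u\circ C_\la$, which is compact by (W4). The functor $\id\boxtimes c^L_{\la^*}$ preserves compact objects, because it has a right adjoint in $\cP$.

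Hence both $\Theta$ and $\Theta'$ respect the property of preserving compact objects. Their composites are given by composition with autoequivalences, so they also reflect it. Theorem \ref{thm:main} thus identifies $\Fun^c_\g$ with the invariant objects which are compact in $L(\bmu,\bla^*)$. By (W4) and the exactness of the $E_i$, these form the thick closure of $S$.
\end{proof}

\begin{theorem}\label{thm:arc}
Let $k=\mathbb C$ and $\g=\fsl_2$. If $m+n=2r$, then
\[
\Fun^c_{\fsl_2}(L^{\otimes m},L^{\otimes n})\simeq\Perf(H^r).
\]
If $m+n$ is odd, this category is zero. In particular, $\REnd(\id_{L(1)})\simeq\mathbb C[t]/t^2$, with $t$ in cohomological degree $2$.
\end{theorem}

\begin{proof}
In the odd case there is no weight zero. In the even case, we use the known description of the weight zero part of $T^{1,\dots,1}$ with $2r$ red strands. It is Morita equivalent to a Koszul algebra whose Koszul dual is the extended arc algebra \cite{Web16}; see also \cite{BGS,Str,BS}. The simple modules are thereby labelled by cup diagrams, possibly with rays, and $H^r$ is the truncation of the extended arc algebra to the diagrams without rays. Up to sign, the class of a simple module in $(\mathbb C^2)^{\otimes2r}$ is the product of one invariant vector for each cup and one standard basis vector for each ray \cite{FK,BS}.

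Such a class is invariant exactly when there are no rays. Since $E$ is exact, it annihilates a module exactly when it annihilates its class. So the cohomology of $\REnd(S)$ is $H^r$. By Koszulity, this dg algebra is formal. Now apply Proposition \ref{prop:minuscule}.
\end{proof}

\subsection{Reconstruction from multiplicity categories}

\begin{definition}\label{def:finite}
A \emph{finite abelian $2$-representation} is a graded $k$-linear abelian category $\cV$ with an ordinary right action of $\cB$ such that:
\begin{itemize}
\item the $F_i$ have right adjoints, and Rouquier's conditions hold;
\item only finitely many $\cV_\mu$ are nonzero, all objects have finite length, and simple objects have endomorphism ring $k$;
\item the dot is nilpotent on each $F_iX$.
\end{itemize}
The $E_i$ and $F_i$ are exact by (U1), so $\Ind D^b(\cV)$ is a $2$-representation.
\end{definition}

For a black word $w$, we write $E_w$ for the right adjoint of $-\circ w$.

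\begin{construction}\label{cons:Psi}
Let $S\in\cV_\la$ satisfy $\End(S)=k$ and $E_iS=0$ for all $i$. By \eqref{eq:rho}, the weight $\la$ is dominant and $\End(F_iS)$ has dimension $\la^i$. So $x^{\la^i}=0$ on $F_iS$, and $\la w\mapsto S\circ w$ defines a $\cB$-linear functor $T^\la\to\cV$. Let $\Psi_S$ be its right exact extension to finite-dimensional $T^\la$-modules. It is again $\cB$-linear.

By Theorem \ref{thm:automatic}, the functor $\Psi_S$ commutes with $E_i$ on projective modules. The functor $E_i$ is exact and preserves projectives. Hence $\Psi_S$ commutes with $E_i$ on all modules.
\end{construction}

\begin{proposition}\label{prop:generation}
Let $\cV$ be a finite abelian $2$-representation of $\fsl_N$. Then $D^b(\cV)$ is the thick closure of the images of all $\cB$-linear functors $T^\bla\to\cV$, where $\bla$ runs over the sequences of fundamental weights.
\end{proposition}

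\begin{proof}
Call this closure $\cD$. We use induction on the number of weights of $\cV$. Let $\la$ be a maximal weight. Let $\cV'$ be the graded Serre subcategory of objects $X$ such that $E_wX=0$ whenever $E_wX$ has weight $\la$. It is stable under the $E_i$. It is stable under the $F_i$ by Rouquier's conditions and the maximality of $\la$. Since $\cV'_\la=0$, induction gives $\cV'\subset\cD$.

Choose a sequence $\bla$ of fundamental weights with sum $\la$. Construction \ref{cons:Psi}, applied to the one-dimensional $T^\bla$-module $P_\bla$, gives a morphism $\iota\colon L(\la)\to L(\bla)$ which preserves projectives. It is an equivalence in weight $\la$ and commutes with the $E_w$. Since $\RHom(P_{\la w},-)=\RHom(P_\la,E_w-)$, it is fully faithful. Its right adjoint $\Gamma$ is $t$-exact, and it is $\bB$-linear by Lemma \ref{lem:rightadjoint}.

Every finite-dimensional $T^\la$-module $M$ is isomorphic to $\Gamma(H^0\iota M)$. The fundamental weights of $\fsl_N$ are minuscule. So, by (W4), $M$ has a finite resolution $\Gamma(P_\bullet)$ in which the $P_a$ are projective $T^\bla$-modules.

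Let $S\in\cV_\la$ be simple. The functor $\Psi_S$ commutes with the $E_w$ and is exact in weight $\la$. Hence the complex $\Psi_S\Gamma(P_\bullet)$ has homology $\Psi_SM$ in degree zero, and its other homology lies in $\cV'$. Its terms belong to $\cD$, because $\Psi_S\Gamma$ is $\cB$-linear. Thus $\Psi_SM\in\cD$ for every $M$.

Finally, let $X$ be a simple object which is not in $\cV'$. Choose a simple subobject $S$ of some nonzero $E_wX$ of weight $\la$. The formula $M(\la w)=\Hom(S,E_wX)$ defines a nonzero finite-dimensional $T^\la$-module. The counit $\Psi_SM\to X$ is nonzero, and so it is surjective. Any $E_w$ which takes it to weight $\la$ turns it into the evaluation map $\Hom(S,E_wX)\otimes S\to E_wX$, which is injective. The kernel of the counit therefore lies in $\cV'$, and $X\in\cD$.
\end{proof}

Regard $\fF\subset\Rep(\fsl_N)$ as enriched in $\cP$, and let $\mathsf Y(V)=\Fun_{\fsl_N}(-,V)$ be the enriched presheaf on $\fF$ defined by $V$.

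\begin{theorem}\label{thm:reconstruction}
Let $V=\Ind D^b(\cV)$ for a finite abelian $2$-representation $\cV$ of $\fsl_N$. Then $V$ is the category of algebras for a monad in $\Rep(\fsl_N)$ on a direct sum of objects of $\fF$. For every $2$-representation $W$, the functor
\[
\Fun_{\fsl_N}(V,W)\to\Fun_\fF(\mathsf Y(V),\mathsf Y(W))
\]
is an equivalence.
\end{theorem}

\begin{proof}
Proposition \ref{prop:generation} gives a morphism $f\colon M\to V$ from a direct sum of objects of $\fF$ which preserves compact objects and whose image generates. Its right adjoint $g$ is conservative and preserves colimits, and it is a morphism by Lemma \ref{lem:rightadjoint}. The first assertion follows from the Barr--Beck theorem \cite[\S4.7.3]{HA}. Moreover, $\id_V$ is the colimit of the bar construction $(fg)^{\bullet+1}$.

It follows that $f^*\colon\Fun_{\fsl_N}(V,W)\to\Fun_{\fsl_N}(M,W)$ is conservative. It preserves colimits and has the left adjoint $g^*$, so it is monadic, with monad $(gf)^*$. The functor $\mathsf Y$ preserves adjunctions and colimits in morphism categories, so the same argument applies to $\mathsf Y(f)^*$.

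The functor $\mathsf Y$ also preserves direct sums, since these agree with products on both sides. The enriched Yoneda lemma \cite{Hin} therefore gives $\Fun_{\fsl_N}(M,W)\simeq\Fun_\fF(\mathsf Y(M),\mathsf Y(W))$. This equivalence identifies the two monads, which proves the second assertion.
\end{proof}

\subsection{The universal property of the Kac--Moody 2-category}

Let $\g$ be arbitrary again, and let $\la$ be dominant. A $2$-representation $V$ has \emph{highest weight $\la$} if it is generated by the objects $v\circ w$, for $v\in V_\la$ and black words $w$.

\begin{definition}
Let $\fA_\la$ be obtained from $\fU^\infty$ by inverting $0\to\id_\mu$ for all $\mu\not\le\la$. The \emph{bubble algebra} $Z_\la$ is the $E_2$-algebra of endomorphisms of $\id_\la$ in $\fA_\la$. For an augmented $E_2$-algebra $Z$, we write
\[
Z^!=\REnd_{k\otimes_Zk}(k)
\]
for its Koszul dual. This is the linear dual of the twofold bar construction of $Z$.
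\end{definition}

The action of $Z_\la$ on $L(\la)_\la=D(k)$ provides an augmentation $Z_\la\to k$.

\begin{theorem}\label{thm:bubbles}
The functor $V\mapsto V_\la$ is an equivalence from the $2$-representations of highest weight $\la$ to the $\Mod(Z_\la)$-modules in $\cP$. Moreover,
\[
Z_\la^!\simeq\REnd(\id_{L(\la)})\simeq\REnd_{T^{\la,\la^*}}(C_\la).
\]
\end{theorem}

\begin{proof}
By Rouquier's conditions, each word in the $E_i$ and $F_i$ is a retract of a sum of words in which all the $E_i$ are applied first. In $\fA_\la$, such a word with source $\la$ vanishes unless it contains no $E_i$. By the argument of Remark \ref{rem:universal}, the category $\fA_\la(\la,\mu)$ is thus the thick closure of the words in the $F_i$. In particular, $\fA_\la(\la,\la)$ is the thick closure of its unit, and so it is monoidally equivalent to $\Perf(Z_\la)$ \cite[\S7.1.2]{HA}.

Restriction of $\fA_\la$-modules to the object $\la$ has a fully faithful left adjoint. It sends $\cC$ to the module with weight categories
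\[
\cC\otimes_{\Mod(Z_\la)}\Ind\fA_\la(\la,\mu),
\]
which has highest weight $\la$. Conversely, let $V$ have highest weight $\la$. The counit at $V$ is an equivalence in weight $\la$, and it commutes with the $E_w$. Since $\RHom(v\circ w,-)=\RHom(v,E_w-)$, it is fully faithful. Its image contains generators, so it is an equivalence. This proves the first assertion.

It follows that $\Fun_\g(L(\la),L(\la))$ is the category of $\Mod(Z_\la)$-linear endofunctors of $D(k)$. These are the modules over $k\otimes_{Z_\la}k$, and the identity corresponds to $k$. This gives the first equivalence in the display. The second is Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
Up to a shift, Webster's homology of the $\la$-coloured unknot is the derived tensor product of $C_\la$ with itself over $T^{\la,\la^*}$ \cite[\S\S7--8]{Web17}. Its linear dual is $\REnd(C_\la)$. For $\fsl_2$, it agrees with the coloured homology of Cooper and Krushkal \cite{Web16}.
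\end{remark}

In the next proof we use the following bubble. Suppose that $\la^i=1$, and let $\pi\colon E_iF_i\to\id_\la$ be the last component of the inverse of \eqref{eq:rho}. We put $p=\pi\cdot E_ix\cdot\eta\in\End_\cU(\id_\la)$.

\begin{theorem}\label{thm:failure}
Consider the restriction functor from $\fU$-modules in $\cP$ to $\Rep(\g)$.
\begin{enumerate}
\item If $\g$ has a minuscule fundamental weight $\la$, then it is not locally fully faithful. The endomorphisms of $\id_{L(\la)}$ are infinite-dimensional over $\fU$ and finite-dimensional over $\fU^\infty$.
\item If $\g=\fsl_2$, then it is not essentially surjective.
\end{enumerate}
In particular, $\fU^\infty\to\fU$ is not an equivalence in these cases.
\end{theorem}

\begin{proof}
(1) Over $\fU^\infty$, the endomorphisms are $\REnd(C_\la)$, which is finite-dimensional by (W4). Define $Z$ in the same way as $Z_\la$, but starting from $\fU$. The proof of Theorem \ref{thm:bubbles} shows that the endomorphisms over $\fU$ are $Z^!$.

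Let $i$ be the index with $\la^i=1$, and deform the cyclotomic relation $x_1=0$ on words beginning with $i$ to $x_1=s$. The resulting algebras are projective over $k[s]$, and their modules carry a $k[s]$-linear action of $\cU$ \cite{KK,Rou12}. The action in weight $\la$ gives a map of augmented $E_2$-algebras $Z\to k[s]$ which sends $p$ to $s$.

On the other hand, $\End_\cU(\id_\la)$ is an ordinary commutative ring. So $s\mapsto p$ defines maps of $E_2$-algebras $k[s]\to\End_\cU(\id_\la)\to Z$. Thus $k[s]$ is an augmented retract of $Z$, and $k[s]^!$ is a retract of $Z^!$. But $k[s]^!$ is a polynomial algebra on a class of cohomological degree $2$.

(2) Let $\cC\in\cP$, and let $x$ be an endomorphism of $\id_\cC$. Since $k[x]$ is a free associative algebra, $x$ defines a module over the full sub-$(\infty,2)$-category of $\fB$ on the weights $\pm1$. In this module $V_1=V_{-1}=\cC$, the functor $F$ is the identity, and the dot is $x$. Take the left Kan extension to $\fB$, and divide by the submodule of weights less than $-1$. The result $V$ vanishes outside the weights $\pm1$. Rouquier's conditions only ask that $F\colon V_1\to V_{-1}$ be an equivalence, so $V$ is a $2$-representation. The bubble $p$ acts on $V_1$ by $x$.

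Now let $A=\bigoplus_nC_*(\mathrm{Br}_n;k)$ be the free $E_2$-algebra on a class $x$ of degree zero, where $\mathrm{Br}_n$ is the braid group. Take $\cC=\Mod(A)$, with the endomorphism of the identity given by $x$. The map of $E_2$-algebras $A\to\REnd(\id_\cC)$ is injective on homology, because evaluation at the free module splits it.

Suppose that $V$ extends to $\fU$. Then $x$ is the image of $p$. Since $A$ is free, the map $A\to\REnd(\id_\cC)$ factors through the ordinary ring $\End_\cU(\id_1)$. It therefore annihilates $H_1(\mathrm{Br}_2;k)\cong k$, which is a contradiction.
\end{proof}

\end{document}
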